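\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\AdS}{\mathbb{ADS}^{2,1}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb R)}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\da}{\,\mathrm{da}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Convex subsets of anti-de Sitter space]{Existence and Uniqueness of Convex Subsets of Anti-de Sitter Space with Prescribed Metrics and Gluing Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

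\begin{abstract}
Let $h^+$ and $h^-$ be conformal metrics on the disc, possibly singular, with curvature at most $-1$ and with conformal factors bounded in mean. Let $f$ be a quasi-symmetric map. We prove that, up to isometry, exactly one globally hyperbolic convex subset of three-dimensional anti-de Sitter space has induced metrics $h^\pm$ and gluing map $f$. This removes the regularity and pinching hypotheses from a theorem of Mesbah and answers his uniqueness question. It also proves the conjecture of Mess that a maximal globally hyperbolic anti-de Sitter manifold is determined by the metrics on the boundary of its convex core.
\end{abstract}

\maketitle

\section{Introduction}

Anti-de Sitter space $\AdS$ is the model of three-dimensional Lorentzian geometry of curvature $-1$. Mess \cite{Mess} showed that maximal globally hyperbolic anti-de Sitter manifolds with a closed Cauchy surface $S$ of genus at least $2$ behave much like quasi-Fuchsian manifolds. In particular, such a manifold has a convex core bounded by two pleated hyperbolic surfaces. Two conjectures of Mess say that the manifold is determined by the metrics of these surfaces, and also by their bending laminations.

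Diallo \cite{Dia} realized every pair of hyperbolic metrics on the boundary of a convex core. Tamburelli \cite{Tam} realized every pair of smooth metrics of curvature $K<-1$ on the boundary of a convex manifold $S\times[0,1]$. Recently Prosanov, Schlenker and Smith \cite{PSS} proved that Tamburelli's manifold is unique, and deduced the conjecture on bending laminations. To our knowledge the conjecture on metrics has remained open. Its hyperbolic analogue was proved by Dular and Schlenker \cite{DS}. For singular metrics, Labeni \cite{Lab} proved existence in the Fuchsian case, and Prosanov \cite{Pro} proved existence for cone-metrics, with uniqueness when they are small.

Bonsante, Danciger, Maloni and Schlenker introduced a universal version of the problem, in which no group acts. The two boundary components are discs that meet along a quasi-circle at infinity, and the marking is replaced by the gluing map between their ideal boundaries.

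\begin{theorem}[{\cite[Theorems D and E]{BDMS}}]\label{bdms}
Every normalized quasi-symmetric map is the gluing map of the convex hull of some quasi-circle. For each $K<-1$, it is also the gluing map between the two $K$-surfaces spanning some quasi-circle.
\end{theorem}

Schlenker \cite{Sch20} asked for the extension to variable curvature, and Mesbah obtained the following.

\begin{theorem}[\cite{Mesbah}]\label{mesbah}
Let $h^\pm$ be smooth complete conformal metrics on the disc $\D$ with curvatures in $(-1/\epsilon,-1-\epsilon)$, whose conformal factors have bounded derivatives of all orders. Then every normalized quasi-symmetric map is the gluing map of a globally hyperbolic convex subset with induced metrics $h^\pm$.
\end{theorem}

Mesbah asked whether this subset is unique. We prove both existence and uniqueness for a much larger class of metrics. Write $h_{-1}$, $d_{-1}$ and $\Delta$ for the hyperbolic metric, distance and Laplacian on $\D$.

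\begin{definition}\label{admissible}
A metric $h=e^{2\rho}h_{-1}$, with $\rho:\D\to[-\infty,0]$, is \emph{admissible} if
\begin{itemize}
\item $\rho-\log(1-|z|^2)$ is subharmonic, and $\Delta\rho\ge e^{2\rho}-1$ as distributions;
\item the integrals of $|\rho|$ over hyperbolic balls of radius $1$ are bounded.
\end{itemize}
\end{definition}

The first condition says that $K\le-1$. By the Schwarz lemma \cite{Tro}, every smooth complete conformal metric with $-1/\epsilon\le K\le-1$ is admissible. So is the lift of a hyperbolic cone-metric with angles larger than $2\pi$ on a closed surface. Our convex subsets are accordingly allowed to be non-smooth (Definition \ref{convex}).

\begin{theorem}\label{main}
Let $h^+$ and $h^-$ be admissible metrics and let $f$ be a quasi-symmetric map. There are a globally hyperbolic convex subset $\Omega\subset\AdS$ and isometries $V^\pm:(\D,h^\pm)\to\partial^\pm\Omega$ whose gluing map is $f$. The triple $(\Omega,V^+,V^-)$ is unique up to isometries of $\AdS$. Moreover, $V^\pm$ is smooth on every open set where $h^\pm$ is smooth with $K<-1$.
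\end{theorem}

\begin{corollary}\label{universal}
The convex subset in Theorem \ref{mesbah} and the quasi-circles in Theorem \ref{bdms} are unique up to isometry.
\end{corollary}

\begin{corollary}\label{closed}
Let $M$ be a marked maximal globally hyperbolic anti-de Sitter manifold with a closed Cauchy surface of genus at least $2$. Let $N\subset M$ be a compact convex subset containing the convex core. Then the two marked length metrics on $\partial^\pm N$ determine $(M,N)$. Every pair of metrics with admissible lifts occurs. In particular, $M$ is determined by the metrics on the boundary of its convex core.
\end{corollary}

The uniqueness proof applies to all distances that are uniformly equivalent to the hyperbolic one (Theorem \ref{rigid}). We do not treat data without such a uniform bound, nor gluing maps that are not quasi-symmetric.

For existence we follow the approximation scheme of \cite{BDMS,Mesbah}, with a compactness theorem that needs no bound on principal curvatures. For uniqueness we compare two solutions directly, whereas \cite{PSS} goes through infinitesimal rigidity. The left frames of two isometric surfaces define a third surface $Z$, which resembles the rotation diagram in the classical rigidity proofs for convex surfaces (see \cite{Pog}). It lies in the convex hull of the graph of a circle homeomorphism. This is the hull used by Mess in his proof of Thurston's earthquake theorem. Along each line in the boundary of the hull we find a quantity that increases on one boundary component of $\Omega$ and decreases on the other.

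\subsection*{Outline of the paper}
Sections 2 and 3 contain background. Section 4 studies geodesics on convex surfaces, and Section 5 proves the compactness theorem. Section 6 gives integral formulas for pairs of isometric surfaces, which Section 7 uses to prove uniqueness. Section 8 approximates admissible metrics by smooth periodic ones, and Section 9 completes the proofs.

\section{Preliminaries}

\subsection{Quasi-symmetric maps}
We identify $\partial\D$ with $\mathbb{RP}^1=\R\cup\{\infty\}$. A map is \emph{$k$-quasi-symmetric} if it is the boundary value of a $k$-quasi-conformal homeomorphism of $\D$. It is \emph{normalized} if it fixes $0,1,\infty$. We use three standard facts (see \cite{Hub,BDMS}). Normalized $k$-quasi-symmetric maps form a compact set. Any sequence of $k$-quasi-symmetric maps has a subsequence that converges either to such a map or, away from one point, to a constant. Finally, an orientation-preserving homeomorphism that sends symmetric quadruples to quadruples with cross-ratio in a compact set of non-degenerate values is $k$-quasi-symmetric, with $k$ depending only on that set.

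\subsection{Tame distances}
A length distance $d$ on $\D$ is \emph{tame} if
\[
\varpi^{-1}(d_{-1})\le d\le\varpi(d_{-1})
\]
for some homeomorphism $\varpi$ of $[0,\infty)$. The identity is then a quasi-isometry. By the Morse lemma \cite{BH}, geodesics of $d$ stay close to hyperbolic geodesics, with constants depending only on $\varpi$. Lifts of length distances from closed hyperbolic surfaces are tame, provided they induce the usual topology.

A \emph{datum} is a triple $(d^+,d^-,f)$ of two tame distances and a quasi-symmetric map. A \emph{bounded class} is the set of all data with given $\varpi$ and $k$. It is invariant under M\"obius changes of coordinates on the two discs. Its elements with normalized $f$ form a compact set for locally uniform convergence.

\begin{theorem}[{Reshetnyak \cite[\S7]{Res}, see also \cite{Fil}}]\label{resh}
If $w\not\equiv-\infty$ is subharmonic near a closed disc, then $e^w|dz|$ defines a length distance on that disc which induces the usual topology. If such functions converge in $L^1_{\rm loc}$, their distances converge uniformly.
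\end{theorem}

Admissible metrics with a given bound on the integrals of $|\rho|$ are tame, with a common $\varpi$. Indeed, $d_h\le d_{-1}$ because $\rho\le0$. The family is M\"obius invariant and relatively compact in $L^1_{\rm loc}$. So Theorem \ref{resh} bounds $d_h(z,z')$ from below whenever $d_{-1}(z,z')\ge r>0$.

\section{Anti-de Sitter space}

We refer to \cite{BS20,Mess} for this section. Give the space of real $2\times2$ matrices the form $\langle X,X\rangle=-\det X$, so that
\[
-2\langle X,Y\rangle=X_{11}Y_{22}+X_{22}Y_{11}-X_{12}Y_{21}-X_{21}Y_{12}.
\]
Then $\AdS=\SL/\pm1$, and $(A,B)\in\SL^2$ acts by $X\mapsto AXB^T$. An ideal point is the class of a rank one matrix $xy^T$, which we identify with $([x],[y])\in\mathbb{RP}^1\times\mathbb{RP}^1$. The elementary matrices $E_{11}$ and $E_{22}$ represent $(\infty,\infty)$ and $(0,0)$.

\subsection{Frames}
Put
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad S_1=\diag(1,-1),\qquad S_2=JS_1 .
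\]
The space $\mathfrak p$ of traceless symmetric matrices is a Euclidean plane with orthonormal basis $S_1,S_2$. We write its scalar product with a dot. Left multiplication by $J$ is its rotation by $\pi/2$. A \emph{frame} is a pair $(A,B)\in\SL^2$. It determines the point $AB^T$, the oriented spacelike tangent plane $A\mathfrak pB^T$, and the unit normal $AJB^T$, which we declare to be past-pointing.

\subsection{Quasi-circles}
A \emph{quasi-circle} $C$ is the graph of a quasi-symmetric map. It lifts to a circle of null rays with pairwise negative products. We fix such a lift and work in $\SL$, viewed inside the sphere of rays. If $C$ contains $(\infty,\infty)$, we take the lift through $E_{11}$. The domain of dependence is
\[
D(C)=\{X\in\SL:\langle X,\xi\rangle<0\text{ for all }\xi\in C\}.
\]
A nonzero vector whose products with $C$ are all nonpositive is either timelike or lies on $C$.

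Let $T$ be the self-dual tetrahedron with vertices $E_{11},E_{12},E_{22},-E_{21}$. Its four null edges form the \emph{rhombus}.

\begin{proposition}[\cite{BS10,BDMS}]\label{rhombus}
If the optimal constants of a sequence of quasi-circles tend to infinity, then a subsequence converges to the rhombus after applying isometries.
\end{proposition}

\section{Globally hyperbolic convex subsets}

\begin{definition}\label{convex}
A \emph{globally hyperbolic convex subset} is a set $\Omega\subset D(C)$, where $C$ is a quasi-circle, such that $\Omega\cup C$ is closed and convex in the sphere of rays.
\end{definition}

Every support plane at a point $X\in\partial\Omega\subset\SL$ is spacelike. Its \emph{normal} is the unit timelike vector $N\perp X$ with $\langle N,\cdot\rangle\le0$ on $\Omega$. A \emph{support frame} is a frame tangent to such a plane. The future boundary $\partial^+\Omega$ consists of the points with a past-pointing normal, and $\partial^-\Omega$ of those with a future-pointing normal. These two discs are disjoint, unless $\Omega$ is a totally geodesic plane, in which case both equal $\Omega$.

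Near a point $X_0$ with normal $N_0$, the surface has a \emph{graph chart}
\begin{equation}\label{chart}
X=\ell(z)\,(X_0+z+\phi(z)N_0),\qquad z\in\{X_0,N_0\}^\perp,\quad \ell=(1-|z|^2+\phi^2)^{-1/2},
\end{equation}
with $\phi$ convex. In a small chart the normals are bounded and have pairwise products at most $-1/2$. The induced length distance is bi-Lipschitz to the Euclidean one.

The next lemma is essentially known (compare \cite{Lab} and \cite[Appendix A]{Pro}). Part (2) is a form of Liberman's lemma.

\begin{lemma}\label{metric}
\begin{enumerate}
\item The surfaces $\partial^\pm\Omega$ are locally $\mathrm{CAT}(-1)$.
\item A unit speed geodesic of $\partial^\pm\Omega$ satisfies $\gamma''=\gamma+N\kappa$, where $\kappa$ is a positive measure and $N(s)$ is a normal at $\gamma(s)$.
\item If $\Omega_n\to\Omega$, the induced distances converge uniformly in small graph charts.
\end{enumerate}
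\end{lemma}

\begin{proof}
Let $\phi_n\to\phi$ be convex functions whose graphs satisfy (2). Along a fixed Lipschitz curve, the derivative of $\phi_n$ is given almost everywhere by any subgradient. Hence lengths converge, and $\limsup d_n\le d$. For shortest paths $\gamma_n$, the measures $\gamma_n''-\gamma_n$ take values in a fixed pointed cone. So the $\gamma_n'$ have uniformly bounded variation and subconverge almost everywhere. This gives $d\le\liminf d_n$.

Apply this first to mollifications of $\phi$. They satisfy (2), and have $K\le-1$ by the Gauss equation. This proves (1). Short geodesics of the limit are therefore unique, so they are limits of the $\gamma_n$. Since limits of normals are normals, (2) follows. The first paragraph now proves (3).
\end{proof}

For $P\in\Omega\cup C$, part (2) shows that $u=-\langle\gamma,P\rangle$ satisfies $u''\ge u$. Taking $P=\gamma(0)$, we get
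\begin{equation}\label{cosh}
\cosh d(X,X')\le-\langle X,X'\rangle
\end{equation}
for points joined by a geodesic of $\partial^\pm\Omega$.

\begin{definition}
A \emph{realization} of a datum $(d^+,d^-,f)$ is a globally hyperbolic convex subset $\Omega$ with homeomorphisms $V^\pm:\overline\D\to\partial^\pm\Omega\cup C$ that are isometric on $(\D,d^\pm)$, and whose \emph{gluing map} $(V^-)^{-1}\circ V^+|_{\partial\D}$ is $f$.
\end{definition}

Write $V^+=(x,y)$ on $\partial\D$. After a reflection we may, and always do, assume that $x$ and $y$ preserve orientation. The realization is \emph{normalized} if $f,x,y$ are. The surfaces of a realization are complete $\mathrm{CAT}(-1)$ planes. Their geodesics extend indefinitely \cite[II.5.12]{BH}, and their Gromov boundary is $C$.

\begin{lemma}\label{angle}
In a realization, let $\gamma$ be a geodesic ray of $\partial^\pm\Omega$ ending at $\xi=xy^T\in C$.
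\begin{enumerate}
\item Let $(A,B)$ be a support frame at $\gamma(0)$ with $\gamma'(0)=AS_1B^T$. Put $\bu=A^{-1}x$ and $\bv=B^{-1}y$. After possibly replacing $(A,B)$ by $(-A,-B)$,
\[
\bu^1>0,\qquad \bv^1>0,\qquad \pm\bu^2\ge0\ge\pm\bv^2 .
\]
\item If $\xi=E_{11}$, then $\pm X_{12}/X_{22}$ is nondecreasing and $\pm X_{21}/X_{22}$ is nonincreasing along $\gamma$. In particular, the geodesic from $E_{22}$ to $E_{11}$ lies in $\{\pm X_{21}\le0\le\pm X_{12}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $x=y=(1,0)^T$ and $E_{22}\in C$. The timelike geodesic $\cos a\,\diag(e^n,e^{-n})\mp\sin a\,J$ leaves $\Omega$ at a point of $\partial^\pm\Omega$ with $X_{22}\le e^{-n}$. These points tend to $\xi$, so the segments joining $\gamma(0)$ to them tend to $\gamma$. By convexity, $u=X_{22}=-2\langle X,\xi\rangle$ is bounded on $\gamma$. Together with $u''\ge u$, this forces $u+u'\le0$.

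At $\gamma(0)$ we have $u=\bu\cdot\bv>0$ and $u+u'=2\bu^2\bv^2\le0$. The support condition reads $\pm(\bu^2\bv^1-\bu^1\bv^2)\ge0$. These three inequalities give (1). At almost every time, $\gamma'$ is tangent to every support plane, so (1) applies. The derivatives of $X_{12}/X_{22}$ and $X_{21}/X_{22}$ are then $-2\bv^1\bv^2/u^2$ and $-2\bu^1\bu^2/u^2$. This gives (2).
\end{proof}

\section{Gluing maps and compactness}

\begin{proposition}\label{compact}
Let $(\Omega_n,V_n^\pm)$ be normalized realizations of data in a bounded class.
\begin{enumerate}
\item Along a subsequence the data converge, and the $V_n^\pm$ converge uniformly on $\overline\D$ to a normalized realization $V^\pm$ of the limit datum.
\item Along this subsequence, let $(A_n,B_n)$ be support frames at $V_n^\pm(z_n)$. If $z_n$ stays in a compact subset of $\D$, they are bounded. If $z_n\to\eta\in\partial\D$ and $V^\pm(\eta)=xy^T$, then every limit of $A_n/|A_n|$ has image $\R x$, and every limit of $B_n/|B_n|$ has image $\R y$.
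\item There is $\alpha_0<\pi/2$, depending only on the class, which bounds the angle between $A^{-1}x$ and $B^{-1}y$ for every support frame $(A,B)$ and every $xy^T\in C$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the $C_n$ are uniform quasi-circles.} We adapt the rhombus argument of \cite[Proposition 8.3]{BDMS}. If the claim fails, apply isometries so that $C_n$ tends to the rhombus and contains $E_{11}$ and $E_{22}$. Then $\Omega_n\to T$.

Fix $R>0$. On the geodesic of $\partial^-\Omega_n$ from $E_{22}$ to $E_{11}$, let $\gamma_n$ be the arc where $|\log(X_{11}/X_{22})|\le2R$. Parametrize it by $[0,1]$ with constant speed $L_n$. By Lemma \ref{angle}(2), it accumulates only on diagonal matrices. For $P$ in the interior of $T$, the functions $-\langle\gamma_n,P\rangle$ are eventually convex and bounded. So a subsequence of $\gamma_n$ converges on $(0,1)$ to a curve $\diag(e^r,e^{-r})$, and the derivatives converge almost everywhere. Since $X_{11}$ is convex and increasing, $r(0^+)=-R$. Since $X_{22}$ is convex and decreasing, $r(1^-)=R$. Hence $L_n\to2R$.

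Choose points $\xi_n^1,\dots,\xi_n^4\in C_n$ converging to
\[
E_{11}+E_{12},\quad E_{22}+E_{12},\quad E_{22}-E_{21},\quad E_{11}-E_{21}.
\]
Apply Lemma \ref{angle}(2) to the geodesics $\xi_n^1\xi_n^2$ of $\partial^-\Omega_n$, after changing coordinates. It shows that their limit points satisfy $X_{21}\ge0$ and $X_{12}+X_{21}\le X_{11}+X_{22}$. Their points with $X_{11}/X_{22}=e^{\pm2R}$ therefore subconverge to matrices $\diag(e^{\pm R},e^{\mp R})+\tau E_{12}$. By \eqref{cosh}, these geodesics pass at distance $o(1)$ from both ends of $\gamma_n$. By symmetry, so do the geodesics $\xi_n^3\xi_n^4$.

As $R$ is arbitrary, the corresponding hyperbolic geodesics in the past disc stay within a fixed distance along arbitrarily long arcs. So their distance tends to $0$. The isometry that permutes the vertices of $T$ cyclically reverses time. Thus in the future disc the distance between $\xi_n^2\xi_n^3$ and $\xi_n^4\xi_n^1$ tends to $0$. The cross-ratio degenerates in opposite ways in the two discs, which contradicts the uniform quasi-symmetry of the gluing maps.

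\emph{Step 2: the boundary maps are uniformly quasi-symmetric.} We use the following observation.
\begin{itemize}
\item[$(*)$] If $C_n$ tends to a quasi-circle $C$, then geodesics of $\partial^\pm\Omega_n$ whose endpoints have distinct limits meet a fixed compact subset of $\SL$.
\end{itemize}
To see this, move the endpoints to $E_{11},E_{22}$ and take the point where $X_{11}=X_{22}$. It satisfies $X_{12}X_{21}\le0$, and no point of $C$ satisfies both conditions.

Take quadruples on $C_n$ that are symmetric in the first coordinate. By Step 1 we can apply isometries so that $C_n$ subconverges to a quasi-circle and the four points remain distinct. By $(*)$ and \eqref{cosh}, the geodesics joining them are at bounded mutual distances. By the Morse lemma, the corresponding cross-ratios in $\partial\D$ do not degenerate. Hence the $x_n$, and then the $y_n$, are uniformly quasi-symmetric. Pass to a subsequence along which they, the data and $\Omega_n\cup C_n$ converge.

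\emph{Step 3: proof of (2).} Move the frame $(A_n,B_n)$ to $(I,I)$. Every $xy^T$ on the moved curve has $x\cdot y>0$, and $\det(y,x)$ does not change sign. The associated quasi-symmetric maps thus rotate all lines by angles in a fixed interval of length $\pi/2$, and cannot tend to a constant. So the moved curves subconverge to a quasi-circle. By $(*)$ and \eqref{cosh}, their three points with first coordinates $0,1,\infty$ correspond to a triple in $\partial\D$ whose centre is at bounded distance from $z_n$. The matrices $A_n$ and $B_n$ send non-degenerating triples to the images of this triple under the two boundary maps. This proves (2).

\emph{Step 4: convergence.} By (2), the $V_n^\pm$ are locally uniformly Lipschitz for $d_n^\pm$. They subconverge on $\D$ to maps $V^\pm$. By \eqref{cosh}, a sequence $V_n^\pm(z_n)$ can be bounded only if $z_n$ is. So the images of $V^\pm$ cover the boundary of the limit set $\Omega$ in $\SL$. Moreover $\langle V^\pm(z),V^\pm(z')\rangle<-1$ for $z\ne z'$. Thus $V^\pm$ is injective and $\partial\Omega$ contains no null ray. If $X\in\Omega$ and $\xi\in C$ were orthogonal, $X+\R_+\xi$ would be such a ray. Hence $\Omega\subset D(C)$. By Lemma \ref{metric}(3), $V^\pm$ is an isometry onto $\partial^\pm\Omega$.

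If (3) failed, we could renormalize so that the offending frames lie over the centre of $\D$. In the limit we would find a point of $\Omega$ orthogonal to a point of $C$. This proves (3).

Finally, let $z_n\to\eta\in\partial\D$, with $A_n/|A_n|\to xk^T$ and $B_n/|B_n|\to yk'^T$. Apply (3) at a boundary point other than $\eta$. It gives $k\cdot k'\ne0$. Hence $V_n^\pm(z_n)=A_nB_n^T$ tends to $xy^T$ as a ray, and the convergence is uniform on $\overline\D$.
\end{proof}

\section{Pairs of isometric surfaces}

Consider two normalized realizations of the same datum, with boundary maps $(x_1,y_1)$ and $(x_2,y_2)$. We identify the two circles at infinity by $f$. On either side, write $X=V_1^\pm$ and $Y=V_2^\pm$, and use the graph charts of $X$ as coordinates on $\D$. In these charts $X$ and $Y$ are Lipschitz. Almost every point is \emph{regular}: both maps are differentiable there and induce the same metric and orientation.

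\subsection{The surfaces $Z$ and $Z'$}
At a regular point choose an oriented isometry $\theta$ from the tangent plane to $\mathfrak p$. There are frames with
\[
X=A_1B_1^T,\quad dX=A_1\theta B_1^T,\qquad Y=A_2B_2^T,\quad dY=A_2\theta B_2^T .
\]
Changing $\theta$ multiplies all four matrices on the right by the same rotation. We call $(A_1,B_1,A_2,B_2)$ a \emph{double frame}, and put
\[
Z=A_1A_2^T,\qquad Z'=B_1B_2^T .
\]
Lift $x_i(\eta)$ and $y_i(\eta)$ continuously to unit vectors of $\R^2$, starting from $(1,0)^T$ at $\eta=\infty$. Then $\Lambda=x_1x_2^T$ and $\Lambda'=y_1y_2^T$ are closed curves of null vectors.

Put $\bu_i=A_i^{-1}x_i(\eta)$ and $\bv_i=B_i^{-1}y_i(\eta)$. The ray to $\eta$ has the same initial direction for both surfaces, so Lemma \ref{angle}(1) applies to both with the same $\theta$. It shows that $\bu_1\cdot\bu_2$ never vanishes. We fix the relative sign of the two frames by making this product positive. With Proposition \ref{compact}(3) we get, for all $\eta$ and all $i,j$,
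\begin{equation}\label{order}
\angle(\bu_1,\bu_2)\le\alpha_0,\qquad\angle(\bv_1,\bv_2)\le\alpha_0,\qquad\pm\det(\bv_i,\bu_j)\ge0 .
\end{equation}
Taking $\eta=0,\infty$ shows that $Z$ and $Z'$ have positive diagonal entries. The last paragraph of the proof of Proposition \ref{compact} now applies to $Z$ and $Z'$. It gives, as rays,
\begin{equation}\label{infinity}
Z\to\Lambda(\eta)\quad\text{and}\quad Z'\to\Lambda'(\eta)\qquad\text{when }z\to\eta .
\end{equation}

\subsection{Computations for smooth surfaces}
Suppose for now that the surfaces are smooth, with area form $\mathrm{da}$. Differentiating $X$ and $Y$, and using the symmetry of second derivatives, gives
\begin{equation}\label{structure}
A_i^{-1}dA_i=\omega J+\tfrac12(\theta+JW_i\theta),\quad
B_i^{-1}dB_i=\omega J+\tfrac12(\theta-JW_i\theta),\quad
d\theta=-2\omega\wedge J\theta .
\end{equation}
The last equation determines $\omega$, so $\omega$ does not depend on $i$. The shape operators $W_i$ are symmetric endomorphisms of $\mathfrak p$, and $\pm W_i\ge0$ on $\partial^\pm$. Put $W=\frac12(W_1+W_2)$ and
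\[
H=\tr W\da,\qquad Q(b,c)=(b\cdot JW\theta)\wedge(c\cdot\theta)=(WJb\cdot Jc)\da,\qquad Q(b)=Q(b,b).
\]
Thus $H$ and $Q$ are nonnegative on the future side and nonpositive on the past side. We have $W_i\theta\wedge\theta=\theta\wedge W_i\theta=-J\tr W_i\da$, so \eqref{structure} gives
\begin{align*}
dZ&=A_1(\theta+JW\theta)A_2^T,& d(A_1\theta A_2^T)&=ZH,\\
dZ'&=B_1(\theta-JW\theta)B_2^T,& d(B_1\theta B_2^T)&=-Z'H .
\end{align*}
For linear forms $\lambda=\tr(L^T\,\cdot\,)$ and $\lambda'=\tr(L'^T\,\cdot\,)$, define
\[
t=\lambda(Z),\quad\beta=\lambda(A_1\theta A_2^T)=b\cdot\theta,\qquad
t'=\lambda'(Z'),\quad\beta'=\lambda'(B_1\theta B_2^T)=b'\cdot\theta .
\]
Then
\begin{equation}\label{system}
dt=\beta+b\cdot JW\theta,\quad d\beta=tH,\qquad dt'=\beta'-b'\cdot JW\theta,\quad d\beta'=-t'H .
\end{equation}
In particular $dt\wedge\beta=Q(b)$ and $dt'\wedge\beta'=-Q(b')$. Finally, let $m=\tr(X^TLYL'^T)$. The identity $SR+RS=(\tr R)S+\tr(RS)I$ for $S\in\mathfrak p$, applied to $R=A_1^TLA_2$, gives
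\begin{equation}\label{dm}
dm=t\beta'+t'\beta .
\end{equation}
The function $m$ depends only on the positions $X$ and $Y$. For general surfaces it is therefore Lipschitz, and \eqref{dm} holds at regular points.

\subsection{Stokes' formula for general surfaces}
The proof of the next lemma uses a device familiar from the work of Pogorelov and from Perelman's DC charts.

\begin{lemma}\label{BV}
In graph charts, $dX$ and $dY$ have locally bounded variation. Along a convergent sequence of pairs they converge almost everywhere.
\end{lemma}

\begin{proof}
For $X$ this follows from \eqref{chart}. Let $P$ have negative product with all normals of the second surface near the given point. Such vectors form a nonempty open set. The function $u=-\langle Y,P\rangle$ satisfies $u''\ge u$ along geodesics. The surface $X+\epsilon uN_0$ is the graph of the Lipschitz function $\phi_\epsilon=\phi+\epsilon u/\ell$.

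At a regular point $z$, let $l$ be the linear form that vanishes on the tangent plane of this graph and has $l(N_0)=1$. For small $\epsilon>0$, independent of $z$, the form $l$ is positive on all nearby normals of the first surface. So along each geodesic from $z$, the function $v=l(X+\epsilon uN_0)$ satisfies $v''\ge v$ and $v(0)=v'(0)=0$. Hence $v\ge0$. Thus $\phi_\epsilon$ lies above its tangent planes at a dense set of points, and is convex. It follows that the entries of $Y/\ell$ are differences of convex functions. The same $\epsilon$ works along a convergent sequence, and gradients of convergent convex functions converge almost everywhere.
\end{proof}

A \emph{horizontal form} is an expression $\alpha=a\cdot\theta$, independent of the choice of $\theta$, where $a$ is a $C^1$ function of the double frame. A \emph{test function} is a smooth function $\chi$ of $(X,Y)$ with compact support in $\D$. Its differential $d\chi=\nabla\chi\cdot\theta$ is horizontal. By \eqref{structure}, $d\alpha$ is formally a linear combination of $\mathrm{da}$, $W_1\da$ and $W_2\da$, whose coefficients are continuous functions of the double frame.

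\begin{proposition}\label{stokes}
One can define $W_1\da$ and $W_2\da$ as measures on the space of double frames, locally finite over $\D$ and with $\pm W_i\da\ge0$, so that
\[
\int d(\chi\alpha)=0
\]
for every test function $\chi$ and horizontal form $\alpha$. These measures are carried by a set of double frames that is bounded over compact subsets of $\D$. On this set, over a point $z$, the matrix $Z$ is a nonnegative combination of two limits at $z$ of its values at regular points. The same holds for $Z'$.
\end{proposition}

\begin{proof}
We work in one chart. The local measures can be patched by a partition of unity, because the resulting error terms involve only $\mathrm{da}$ and add up to zero.

The jet $j=(X,Y,dX,dY)$ has bounded variation. It takes values in a compact subset of the manifold of isometric pairs of spacelike jets. Choose $\theta$ by the Gram--Schmidt process. The coefficients of $\chi\alpha$ in the chart are then $C^1$ functions of $j$. We compute its distributional derivative, whose integral is zero, by the chain rule \cite[Theorem 3.96]{AFP}.

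The diffuse part of the derivative obeys the ordinary chain rule. So the diffuse part of $Dj$ is tangent to the manifold of isometric jets, and its second derivatives are symmetric. These pointwise facts are all that was used to obtain \eqref{structure}. Hence the diffuse part of $d(\chi\alpha)$ is given by the formal expression, with symmetric measures $W_i\da$.

To find their sign, let $w$ be the coordinate of $Y$ in a graph chart of the second surface, with convex function $\phi$. For a mollification $\phi_\delta$, the chain rule gives
\[
D^2(\phi_\delta\circ w)-(\nabla\phi_\delta\circ w)\cdot D^2w\ge0 .
\]
In the limit the same holds for $\phi$, with a measurable choice of subgradients. Where $dY$ is approximately continuous, $Y$ is differentiable and the subgradient is unique. The diffuse part of this inequality therefore says $\pm W_2\da\ge0$. The same argument applies to $W_1$.

At almost every point of the jump set, the two traces of $dX$ agree on the tangent line, and so do those of $dY$. On both sides choose $\theta$ so that it sends the unit tangent to $S_1$. The two frames of each surface then differ by a boost about this tangent. So the double frames on the two sides are the ends of a path
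\[
A_i(\tau)=A_ie^{-\tau r_iS_1/2},\qquad B_i(\tau)=B_ie^{\tau r_iS_1/2},\qquad 0\le\tau\le1,
\]
where $\tau=1$ is the side towards which $S_2$ points. The plane at $\tau=0$ is a support plane, so $\pm r_i\ge0$. The relative sign of the frames is correct at $\tau=1$, as one sees from \eqref{order} by choosing $\eta$ with $\bu_1^2=0$.

The jump of the tangential component of $\chi\alpha$ is the integral of its $\tau$-derivative. This gives the formal expression again, with $\mathrm{da}=0$ and $W_i\da=r_i\,S_2\otimes S_2\,d\tau\,ds$, where $s$ is arc length. We add these measures, placed on the interpolating double frames. Since $Z(\tau)=A_1e^{-\tau(r_1+r_2)S_1/2}A_2^T$ is a nonnegative combination of $Z(0)$ and $Z(1)$, and likewise for $Z'$, the last assertions hold.
\end{proof}

From now on, integrals involving $H$ or $Q$ are taken over double frames. The formulas \eqref{system} are formal consequences of \eqref{structure}, so they can be used in Proposition \ref{stokes}. The limits \eqref{infinity} and all inequalities $\lambda(Z)\ge0$ pass from regular points to the double frames that carry the measures.

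Let $\tilde\lambda$ be the trace, with associated $\tilde t$, $\tilde b$, $\tilde\beta$. It is positive on $\Lambda$, and $\tilde t$ is locally bounded below by a positive constant. Applying Proposition \ref{stokes} to $\tilde\beta$ bounds the mass of $H$ over compact sets. By Proposition \ref{compact}, these bounds are uniform in a bounded class.

\subsection{The maximum principle and Green's formula}

\begin{lemma}\label{max}
\begin{enumerate}
\item We have $b=0$ almost everywhere on $\{t=0\}$, and $b'=0$ almost everywhere on $\{t'=0\}$. If $L'$ has rank one, then $\{t'=0\}$ has zero area.
\item If $\lambda\ge0$ on $\Lambda$, then $t\ge0$.
\item If $x_1=x_2$, then $X=Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta^*=Jb\cdot\theta$, so that $\beta\wedge\beta^*=|b|^2\da$.

(1) Apply Stokes' formula to $\epsilon\arctan(t/\epsilon)\,\alpha$ and let $\epsilon\to0$. This gives $\int_{t=0}\chi\,dt\wedge\alpha=0$. With $\alpha=\beta$ we get $Q(b)=0$ on $\{t=0\}$, hence $Q(b,\cdot)=0$ there. With $\alpha=\beta^*$ we then get $b=0$. The proof for $t'$ is the same. If $t'=0$ and $b'=0$, then $B_1^TL'B_2$ is antisymmetric, so it cannot have rank one.

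(2) By adding $\epsilon\tilde\lambda$ we may assume $\lambda>0$ on $\Lambda$. By \eqref{infinity}, $t>0$ outside a compact set. Let $g(t)=-\min(t,0)^2$. Then
\[
0=\int d(g\beta)=\int g'Q(b)+tgH ,
\]
and the two terms have the same sign. So $H$ vanishes on $\{t<0\}$, and hence so do both $W_i\da$. Now \eqref{structure} gives $0=\int d(g\beta^*)=\int(g'|b|^2+2tg)\da$. Thus $t\ge0$.

(3) For $L=J$ the form $\lambda$ vanishes on $\Lambda$. So $t=0$ by (2), and $\beta=0$ by (1). By \eqref{dm}, $m$ is constant for every $L'$. Hence $X^TJY=JX^{-1}Y$ is constant. The normalization at $0,1,\infty$ gives $X=Y$.
\end{proof}

Let $u=U(Z)$ with $U$ smooth. Put $\beta_u=dU(A_1\theta A_2^T)=b_u\cdot\theta$ and $\mathcal Lu=d\beta_u-uH$. For a smooth function $g=g(t')$, the form $\Psi=ug'\beta'+g\beta_u$ satisfies
\begin{align*}
d\Psi&=g\,\mathcal Lu-ug''Q(b')+u(g-t'g')H,\\
d(ug)&=\Psi+(gb_u-ug'b')\cdot JW\theta ,
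\end{align*}
by \eqref{system} and the symmetry of $Q$. Take $g=g_\delta$ convex, zero on $(-\infty,0]$ and of slope $1$ on $[\delta,\infty)$. Apply Stokes' formula to $\chi\Psi$ and to $ug\,d\chi$, and let $\delta\to0$. We obtain a version of Kato's inequality:
\begin{equation}\label{green}
\begin{aligned}
\lim_{\delta\to0}\int\chi u\,g_\delta''Q(b')
&=\int_{t'>0}d\chi\wedge(u\beta'+t'\beta_u)+\int_{t'>0}\chi t'\mathcal Lu\\
&=\int_{t'>0}Q(t'b_u-ub',\nabla\chi)+\int_{t'>0}\chi t'\mathcal Lu .
\end{aligned}
\end{equation}
For $u=t$ we have $\mathcal Lu=0$, and \eqref{dm} gives
\begin{equation}\label{nu}
\nu_\lambda(\chi):=\int_{t'>0}d\chi\wedge dm=\lim_{\delta\to0}\int\chi t\,g_\delta''Q(b').
\end{equation}
So if $\lambda\ge0$ on $\Lambda$, then $\nu_\lambda$ is a positive measure on the future side and a negative measure on the past side. For smooth surfaces this says that $m$ is monotone along $\{t'=0\}$, in opposite directions on the two sides.

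\section{Rigidity}

\begin{theorem}\label{rigid}
A datum has at most one realization up to isometry.
\end{theorem}

\subsection{Configurations}
Fix a bounded class. A \emph{configuration} consists of two normalized realizations of one datum in the class, together with a linear form
\[
\lambda(Z)=pZ_{12}-qZ_{21},\qquad|p|+|q|=1,
\]
that is nonnegative on $\Lambda$. Evaluating at $\eta=1$ and $\eta=-1$ shows that $pq>0$. The \emph{contact set} $\mathcal K=\{\eta:\lambda(\Lambda(\eta))=0\}$ contains $0$ and $\infty$. Its complementary arcs are called \emph{gaps}. There is no gap if and only if $x_1=x_2$. By Proposition \ref{compact}, the space $\mathcal X$ of configurations is compact.

A positively ordered triple $(\eta_0,\eta_1,\eta_\infty)$ with $\eta_0,\eta_\infty\in\mathcal K$ gives a new configuration, obtained by moving the triple to $(0,1,\infty)$ and normalizing again. The function $s=\frac12\log(X_{11}/X_{22})$ maps the arc $(0,\infty)$ homeomorphically onto $\R$. For $c\in\mathcal X$, let $c_a$ be the configuration given by $(0,\eta,\infty)$, where $\eta>0$ and $s(\eta)=a$. This defines a continuous flow on $\mathcal X$. It acts by diagonal matrices and replaces $s$ by $s-a$.

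Unless stated otherwise, we take $t'=Z'_{12}$. Then
\[
m=pX_{11}Y_{22}-qX_{21}Y_{12}.
\]
Since $\det B_i=1$, we have
\[
Y_{12}Z'_{11}-Y_{11}t'=\det(\bv_1,\bu_2)\big|_{\eta=0},\qquad
X_{22}t'-X_{21}Z'_{22}=\det(\bv_2,\bu_1)\big|_{\eta=\infty}.
\]
By \eqref{order}, the sign of $t'$ is almost everywhere locally constant outside the strip
\[
\Sigma^\pm=\{\pm X_{21}\le0\le\pm Y_{12}\}\subset\D .
\]
On both sides, $t'>0$ near the arc $(0,\infty)$ and $t'<0$ near the arc $(-\infty,0)$. The strip accumulates only at $0$ and $\infty$, so $s$ is proper on it. On the strip we have $|m|\ge|p|X_{11}Y_{22}>0$.

\subsection{A monotone quantity}
Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Let $G$ be a smooth function of $(X,Y)$ defined near the strip. Put
\[
F_a^\pm(G)=\varepsilon\int_{t'>0}d\big(\vartheta(s-a)\big)\wedge d(\psi G),
\]
where $\psi$ is a test function supported in the domain of $G$ and equal to $1$ near $\Sigma^\pm\cap\{|s-a|\le1\}$. One may think of this as the value of $G$ on $\{t'=0\}$ at height $a$.

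The integral does not depend on $\psi$. Indeed, a test function vanishing near this part of the strip contributes the integral of an exact form. For the same reason each $\nu_\lambda$ is supported in the strip. For $G=1$ the integral is $1$ or $-1$, by the ordinary Stokes formula. The sign depends only on the orientation of the disc and on the arc near which $t'>0$. It is therefore the same on both sides and for all configurations. We choose the constant $\varepsilon\in\{1,-1\}$ so that $F_a^\pm(1)=1$.

Suppose that $G=\varphi(m_1,\dots,m_r)$, where $m_j$ is associated with a linear form $\lambda_j$. For $a<a'$ put $\chi=\vartheta(s-a)-\vartheta(s-a')\ge0$. Since $d\chi\wedge dG=\sum_jd(\chi\,\partial_j\varphi)\wedge dm_j$, we have
\begin{equation}\label{flux}
F_{a'}^\pm(G)-F_a^\pm(G)=-\varepsilon\sum_j\nu^\pm_{\lambda_j}(\chi\,\partial_j\varphi).
\end{equation}
Define
\[
\mathcal D(c)=F_0^+(\log|m|)-F_0^-(\log|m|).
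\]

\begin{lemma}\label{monotone}
The function $\mathcal D$ is continuous on $\mathcal X$, and vanishes when $x_1=x_2$. It is monotone along the flow, in a direction that depends only on the sign of $p$. If it is constant on an orbit, then $\nu_\lambda^+=\nu_\lambda^-=0$ on that orbit.
\end{lemma}

\begin{proof}
Continuity follows from Lemmas \ref{BV} and \ref{max}(1) and dominated convergence. If $x_1=x_2$, then $p=q$ and $X=Y$, so $m=p$ is constant and $\mathcal D=0$.

Passing from $c$ to $c_a$ multiplies $t'$ and $m$ by positive constants, which are the same on both sides. Since $F_a^\pm(1)=1$, we get $\mathcal D(c_a)=F_a^+(\log|m|)-F_a^-(\log|m|)$. By \eqref{flux},
\[
\mathcal D(c_{a'})-\mathcal D(c_a)=-\varepsilon\big(\nu_\lambda^+(\chi/m)-\nu_\lambda^-(\chi/m)\big).
\]
Here $\nu_\lambda^+\ge0\ge\nu_\lambda^-$, and $m$ has the sign of $p$ on the strips. The last two claims follow.
\end{proof}

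\subsection{The equality case}
Our surfaces may have flat pieces and creases, so the strong maximum principle is not available. The next lemma takes its place.

\begin{lemma}\label{gap}
Let $c^n\to c$ in $\mathcal X$, with $\nu_\lambda^\pm=0$ for each $c^n$. Suppose that each $c^n$ has a gap containing an arc $I_n$, and that $I_n$ converges to $(0,\infty)$ or to $(-\infty,0)$. Then $x_1=x_2$ in $c$.
\end{lemma}

\begin{proof}
We assume $I_n\to(0,\infty)$. In the other case one replaces $\lambda'$ by $-\lambda'$ in Steps 1 and 2, which does not change the measures \eqref{nu}. We write the argument for the future side. On the past side the signs of $H$ and $Q$ are reversed.

\emph{Step 1: the zero set of $t$.} Fix a configuration. We start with a logarithmic estimate in the manner of Moser. Apply Stokes' formula to $\chi^2\beta/(t+\epsilon)$ and to $\log(t+\epsilon)\,d(\chi^2)$. This gives
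\[
\int\chi^2\frac{Q(b)}{(t+\epsilon)^2}=\int\chi^2\frac{tH}{t+\epsilon}+2\int\chi\frac{Q(b,\nabla\chi)}{t+\epsilon}.
\]
By the Cauchy--Schwarz inequality, the left side is bounded as $\epsilon\to0$. So $Q(b)=0$ on $\{t=0\}$, and $Q(b)/t^2$ is locally finite on $\{t>0\}$.

Let $u=\varphi(t)\tilde t$, with $\varphi(t)=\epsilon/(t+\epsilon)$. Then
\[
b_u=\varphi\tilde b+\tilde t\varphi'b,\qquad
\mathcal Lu=\tilde t\varphi''Q(b)+2\varphi'Q(b,\tilde b)+\tilde t\,t\varphi'H .
\]
The functions $t\varphi'$ and $t^2\varphi''$ are bounded and tend to $0$ pointwise with $\epsilon$. Hence $\mathcal Lu$ and $\varphi'Q(b,\nabla\chi)$ tend to $0$ in mass over compact sets. For any linear form $\lambda'$, the right side of \eqref{green} therefore tends to
\[
\Theta(\lambda',\chi)=\int_{t'>0,\ t=0}Q(t'\tilde b-\tilde tb',\nabla\chi).
\]
This expression has three properties.

(a) \emph{If $\{t'>0,\ t=0\}$ lies over a compact subset of $\D$, then $\Theta(\lambda',\cdot)=0$.} Indeed, by \eqref{green} it is nonnegative on nonnegative test functions. It also vanishes on those that are equal to $1$ near that compact set.

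(b) \emph{If $\nu_\lambda=0$, then $\Theta(\lambda',\cdot)=\nu_{\tilde\lambda}$.} Indeed, $0\le\tilde t-u\le\tilde t\,t/\epsilon$. So by \eqref{nu}, the left side of \eqref{green} equals $\nu_{\tilde\lambda}(\chi)$ for every $\epsilon$.

(c) \emph{For fixed $\chi=\chi(X)$ and bounded $\lambda'$, the function $\Theta(\lambda',\chi)$ is $\frac12$-H\"older in $\lambda'$, uniformly on $\mathcal X$.} Changing $\lambda'$ by $\delta$ changes the integrand by $O(\delta)H$. It changes the domain only within $\{|t'|\le C\delta\}$. By the Cauchy--Schwarz inequality, it suffices to show that $Q(b')$ has mass $O(\delta)$ on this set, over the support of $\chi$. This follows from Stokes' formula for $\arctan(t'/\delta)\,\beta'$.

\emph{Step 2: all the measures vanish in $c$.} In $c^n$, choose $\lambda_n'$ with
\[
\lambda_n'(y_1y_2^T)=(y_1^1-\epsilon_ny_1^2)(y_2^2-\epsilon_ny_2^1),
\]
where $\epsilon_n>0$ tends to $0$ slowly. Then the closed arc on which $\lambda_n'(\Lambda')\ge0$ lies in the gap. By \eqref{infinity}, property (a) applies to $\lambda_n'$. As $\lambda_n'$ tends to the form $Z'\mapsto Z'_{12}$, properties (b) and (c) show that $\nu_{\tilde\lambda}(\chi)\to0$ along the sequence. This quantity is continuous on $\mathcal X$, as in Lemma \ref{monotone}. So $\nu_{\tilde\lambda}=0$ in $c$. Every linear function of $Z$ is locally bounded by a multiple of $\tilde t$. By \eqref{nu}, the measures $\nu$ of all linear forms vanish in $c$.

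\emph{Step 3: the geodesic from $0$ to $\infty$ is straight.} We now work in $c$. The functions $\mathsf x=Y_{12}/Y_{22}$ and $\mathsf y=X_{21}/X_{11}$ are ratios of the functions $m_{jk}=X_{j1}Y_{k2}$ associated with the entries $Z_{jk}$. By \eqref{flux}, $F_a(\varphi(\mathsf x,\mathsf y))$ is independent of $a$, for every smooth $\varphi$. Now $\mathsf x\to0$ as $s\to-\infty$, and $\mathsf y\to0$ as $s\to+\infty$. So this number is zero if $\varphi$ vanishes for small $|\mathsf x|$, and also if $\varphi$ vanishes for small $|\mathsf y|$.

Suppose that $(\mathsf x,\mathsf y)\ne(0,0)$ on $\Sigma^+\cap\{|s-a|\le1\}$. Then near this compact set the constant $1$ is a sum of two such functions, contradicting $F_a(1)=1$. Hence there are points $z$ with $Y_{12}=X_{21}=0$ and with $s$ arbitrarily large.

Extend the ray from such a point $z$ to $\infty$ backwards, to a point $\eta\in\partial\D$. Lemma \ref{angle}(2), applied to both surfaces, gives $x_2(\eta)\le0\le y_1(\eta)$. So $\eta=0$. The same lemma shows that $X_{21}=Y_{12}=0$ between $0$ and $z$. Therefore $X_{21}=Y_{12}=0$ on the whole geodesic from $0$ to $\infty$.

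A nonzero null vector cannot be orthogonal to both $X$ and a normal $N$ at $X$. So $N_{21}\ne0$ wherever $X_{21}=0$. Lemma \ref{metric}(2) now gives $\kappa=0$, and the geodesic is a straight line in the first surface. It is a straight line in the second surface for the same reason.

This holds on both sides. So $\partial^+\Omega_i$ and $\partial^-\Omega_i$ meet, and each $\Omega_i$ is a totally geodesic plane. An isometry between two such planes is a M\"obius map at infinity. By the normalization, $x_1=x_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We first show that $\mathcal D=0$ on $\mathcal X$. Restrict to the compact part of $\mathcal X$ where $p$ has a given sign. Replacing $\mathcal D$ by $-\mathcal D$ if necessary, assume that it is nondecreasing along the flow. Let $M$ be its maximum. A forward limit point $c$ of a maximizing configuration has $\mathcal D=M$ on its whole orbit. If $c$ has no gap, then $M=0$ by Lemma \ref{monotone}.

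Otherwise, let $\eta\ne0$ be an endpoint of a gap of $c$. Let $c'$ be a configuration given by a triple $(0,\eta_1,\eta)$. As $\zeta\to0^+$, the normalizations at $(0,\zeta,\infty)$ and at $(0,\zeta,\eta)$ differ by M\"obius maps that tend to the identity. So $c$ and $c'$ have the same backward limit points. Thus $\mathcal D(c'_a)\to M$ as $a\to-\infty$. By monotonicity and maximality, $\mathcal D=M$ on the orbit of $c'$, and so $\nu_\lambda^\pm=0$ there. Since $\infty$ is an endpoint of a gap of $c'$, Lemma \ref{gap} applies to a convergent sequence $c'_{a_n}$ with $a_n\to+\infty$. The limit has $x_1=x_2$, and again $M=0$.

The same argument, with the two ends exchanged, shows that the minimum is $0$. So $\mathcal D=0$, and $\nu_\lambda^\pm=0$ for every configuration.

Now take two normalized realizations of one datum. The curve $\Lambda$ is a Jordan curve in the affine chart $\{\tr=1\}$. Some support plane of its convex hull contains at least two of its points: take its plane if it is planar, and otherwise a support plane at a boundary point of the hull that is not on the curve. If the contact set of this plane had a gap, we could renormalize so that the gap is $(0,\infty)$. Lemma \ref{gap}, applied to a constant sequence, would give $x_1=x_2$, so that there is no gap after all. Hence $\Lambda$ is planar and $x_1=x_2$. By Lemma \ref{max}(3), the two realizations coincide.
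\end{proof}

\section{Approximation}

\begin{proposition}\label{approx}
Let $h=e^{2\rho}h_{-1}$ be admissible. There are numbers $R_n$ with the following property. For any closed surface groups $\Gamma_n\subset\mathrm{PSL}(2,\R)$ of injectivity radius greater than $3R_n$, there are smooth $\Gamma_n$-invariant conformal metrics $h_n$ with $K<-1$ such that:
\begin{itemize}
\item the distances $d_{h_n}$ are tame with a common $\varpi$, and converge to $d_h$ locally uniformly;
\item $h_n\to h$ smoothly on every open set where $h$ is smooth.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\sigma_n$ be the hyperbolic convolution of $\rho$ with a smooth radial probability kernel of radius $1/n$. The function $\sigma_n$ is bounded and has bounded gradient. By Jensen's inequality, $\Delta\sigma_n\ge e^{2\sigma_n}-1$. Let $\psi=\psi_0(d_{-1}(0,\cdot)/R)$, where $\psi_0$ is a smooth function increasing from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. Put
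\[
\rho_n=(1-\psi)(\sigma_n-1/n)-\psi .
\]
For fixed $n$ we have
\begin{align*}
\Delta\rho_n&\ge(1-\psi)(e^{2\sigma_n}-1)-O(1/R),\\
e^{2\rho_n}-1&\le(1-\psi)(e^{2\sigma_n-2/n}-1)+\psi(e^{-2}-1),
\end{align*}
the second by convexity of the exponential. So $\Delta\rho_n>e^{2\rho_n}-1$ if $R=R_n\ge n$ is large. This means $K<-1$.

The function $\rho_n$ equals $-1$ outside the ball of radius $2R_n$. Copy it to the $\Gamma_n$-translates of this ball, and set $h_n=e^{2\rho_n}h_{-1}$. The integrals of $|\rho_n|$ over unit balls are bounded independently of $n$. Moreover $\rho_n\to\rho$ in $L^1_{\rm loc}$, and smoothly where $\rho$ is smooth. Theorem \ref{resh} and the paragraph after it finish the proof.
\end{proof}

\section{The proof of the main theorem}

We need three known results.

\begin{proposition}[{\cite[Proposition 9.1]{BDMS}}]\label{dense}
Every normalized quasi-symmetric map is a uniform limit of normalized, uniformly quasi-symmetric maps, each of which conjugates two Fuchsian representations of a closed surface group.
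\end{proposition}

\begin{theorem}[\cite{Tam}]\label{tam}
Any two smooth metrics with $K<-1$ on a closed oriented surface $S$ of genus at least $2$ are, up to isotopy, the boundary metrics of a globally hyperbolic anti-de Sitter manifold $S\times[0,1]$ with smooth, spacelike, strictly convex boundary.
\end{theorem}

\begin{theorem}[{\cite[Theorem 5.6]{Sch96}}]\label{sch}
Let $V_n$ be smooth spacelike immersions of a disc in $\AdS$, whose induced metrics converge smoothly and have $K\le-1-\epsilon$ for some $\epsilon>0$. Suppose that their $1$-jets at a point $z$ converge, but that the $V_n$ do not converge smoothly near $z$. Then, along some geodesic through $z$, a subsequence converges to an isometry onto a geodesic segment of $\AdS$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Admissible metrics are tame, so uniqueness follows from Theorem \ref{rigid}.

For existence, a M\"obius change of coordinate on the past disc lets us assume that $f$ is normalized. Take $f_n\to f$ from Proposition \ref{dense}, conjugating groups $\Gamma_n^+$ and $\Gamma_n^-$. Surface groups are residually finite. After passing to subgroups of finite index, both injectivity radii are therefore as large as Proposition \ref{approx} requires. Let $h_n^\pm$ be the resulting metrics.

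Apply Theorem \ref{tam} and lift to the universal cover. The equivariant isometries $V_n^\pm$ extend to the circle at infinity \cite{Mess,Mesbah}. Their gluing map is equivariant, so it equals $f_n$. We thus obtain realizations of the data $(d_{h_n^+},d_{h_n^-},f_n)$, which lie in one bounded class. Normalize them. By Proposition \ref{compact}, a subsequence converges to a realization of $(d_{h^+},d_{h^-},f)$.

Suppose that $h^\pm$ is smooth with $K<-1$ near $z$. By the Gauss equation and Proposition \ref{compact}(2), the graph functions near $V^\pm(z)$ satisfy $\det D^2\phi_n\ge c>0$. The same bound holds for the Monge--Amp\`ere measure of the limit. By a theorem of Alexandrov, a convex function of two variables with this property is strictly convex (see \cite[Chapter 2]{Fig}). So the limit surface contains no segment through $V^\pm(z)$. By Theorem \ref{sch}, a subsequence of $V_n^\pm$ converges smoothly near $z$, and $V^\pm$ is smooth there.
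\end{proof}

\begin{proof}[Proof of Corollary \ref{universal}]
The metrics in Theorems \ref{bdms} and \ref{mesbah} are admissible, and their isometric parametrizations extend to homeomorphisms of the closed disc \cite{BDMS,Mesbah}. So these convex subsets are realizations, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
The lifts of the boundary metrics are tame, and the equivariant parametrizations of the lifted surfaces extend to the limit curve \cite{Mess}. Two pairs $(M,N)$ with the same marked metrics thus give two realizations of one datum. By Theorem \ref{rigid}, they differ by an isometry. This isometry conjugates the actions on the limit curves, hence the holonomies, and so it identifies the two pairs.

Given two metrics with admissible lifts, let $f$ be the equivariant boundary map and apply Theorem \ref{main}. By uniqueness, each element of $\pi_1(S)$ acts on the realization through an isometry of $\AdS$. The two components of this action are conjugate to a Fuchsian action by the homeomorphisms $x$ and $y$, so they are Fuchsian. The quotients of $D(C)$ and $\Omega$ are the required $M$ and $N$.
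\end{proof}

\end{document}
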